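\documentclass[11pt,leqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{{\mathbb{R}^n}}
\newcommand{\RG}{(\rn,\gamma_n)}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\lgn}{\mathcal{L}}
\newcommand{\tPhi}{\widetilde{\Phi}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\head}[1]{\bigskip\noindent\textbf{#1.}}

\newtheoremstyle{named}{}{}{\itshape}{}{\bfseries}{.}{5pt}{\thmname{#1}\thmnumber{ #2}\thmnote{ [#3]}}
\theoremstyle{named}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
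\numberwithin{equation}{section}

\begin{document}

\title[Dimension-free nonlinear Calder\'on--Zygmund estimates]{Dimension-free nonlinear Calder\'on--Zygmund estimates\\ in the Gauss space and in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A global Calder\'on--Zygmund inequality is proved for the equation $\dv_\mu\nabla\Phi(\nabla u)=\dv_\mu F$, where $\mu$ is the Gauss measure or any other finite log-concave measure, and for Dirichlet problems in convex domains.
The integrand $\Phi$ is an arbitrary $n$-dimensional Young function which is doubling together with its conjugate.
Neither smoothness, nor strict convexity, nor isotropy, nor a bound on the gap between the growth exponents of $\Phi$ is assumed.
The constants are independent of the dimension, of the measure and of the domain.
In particular, Iwaniec's inequality for the $p$-Laplacian is dimension-free, and Meyer's inequality for the Ornstein--Uhlenbeck operator has a nonlinear counterpart.
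The same estimate is obtained for evolution equations, for every $p>1$.
All these results stem from a pointwise bound for the rearrangement of the energy density, obtained by comparing a solution with its projection onto a set of Lipschitz functions.
\end{abstract}

\subjclass[2020]{35J62, 35K59, 35B65, 46E35, 28C20}
\maketitle

\section{Introduction}

This paper is about the integrability of the gradient of solutions to nonlinear equations in divergence form, with constants that do not depend on the number of variables.

The equations in question read
\begin{equation}\label{eq}
 \dv_\mu\bigl(\nabla\Phi(\nabla u)\bigr)=\dv_\mu F\quad\text{in $\Omega$,}
\end{equation}
and the inequality that we seek is
\begin{equation}\label{cz}
 \|\Phi(\nabla u)\|_{L^q(\Omega,\mu)}\le c\,\|\tPhi(F)\|_{L^q(\Omega,\mu)}\quad\text{for $q\in[1,\infty)$.}
\end{equation}
Here $\Omega\subset\rn$ is an open convex set, $\d\mu=e^{-V}\d x$ is a finite measure with $V$ convex, and $\dv_\mu F=\dv F-\nabla V\cdot F$.
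The function $\Phi\colon\rn\to[0,\infty)$ is convex, and $\tPhi$ is its Young conjugate.
Natural boundary conditions are imposed. When $V=0$, homogeneous Dirichlet conditions are admitted as well.
If $\mu$ is the standard Gauss measure $\gamma_n$ and $\Phi(\xi)=|\xi|^p/p$, then the left-hand side of \eqref{eq} is
\begin{equation}\label{Lp}
 \lgn_p u=\dv\bigl(|\nabla u|^{p-2}\nabla u\bigr)-|\nabla u|^{p-2}\,x\cdot\nabla u,
\end{equation}
and $\lgn_2$ is the Ornstein--Uhlenbeck operator.

For linear equations, inequality \eqref{cz} follows from the boundedness of Riesz transforms.
Its constant is independent of $n$ by theorems of Stein \cite{Ste} in the Euclidean space, of Meyer \cite{Mey} in the Gauss space, and of Bakry \cite{Bak} under nonnegative curvature.
This independence is what makes the estimate available in infinite dimensions.

The nonlinear theory began with Iwaniec \cite{Iwa}, who proved \eqref{cz} for the $p$-Laplacian in $\rn$.
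Among its many developments are the extensions to systems \cite{DM}, to general elliptic equations and boundary value problems \cite{CP,KZ}, to radial integrands with Orlicz growth \cite{Ver}, to parabolic problems \cite{AM,Bog}, and to double phase problems \cite{ColMin}.
These works compare $u$, on small balls, with solutions to a homogeneous equation, and then use maximal functions or coverings.
Two limitations come with this scheme.
The constants depend on $n$.
Moreover, an interior regularity theory for the homogeneous equation must be at hand.
Such a theory is delicate already for $\Phi(\xi)=\sum_i|\xi_i|^{p_i}$, see \cite{BB}, and local solutions can be unbounded if the exponents $p_i$ are far apart \cite{Gia,Mar}.

Rearrangement methods, which go back to Talenti \cite{Tal}, are free from both limitations.
They apply to fully anisotropic integrands \cite{Cia,ACCZ}, and they enabled Cianchi, Musil and Pick \cite{CMP} to characterize the dimension-free Sobolev inequalities for $\lgn_2$ in all rearrangement-invariant spaces.
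However, they work on the level sets of $u$, and their gradient bounds stop at the energy space.
For instance, the bound for $|\nabla u|^*(s)$ in \cite[Section~3]{CMP} is never of smaller order than $s^{-1/2}$.
Rearrangement estimates that go further were found in \cite{CM,BCDKS} for operators of $p$-Laplacian type in the Euclidean setting, with constants depending on $n$.

We show that inequality \eqref{cz} holds for every even convex function $\Phi$, vanishing only at $0$, such that
\begin{equation}\label{growth}
 t^{p}\,\Phi(\xi)\le\Phi(t\xi)\le t^{\bar p}\,\Phi(\xi)\quad\text{for $t\ge1$ and $\xi\in\rn$,}
\end{equation}
where $1<p\le\bar p<\infty$ are arbitrary.
The constant $c$ is explicit, and depends only on $p$, $\bar p$ and $q$.
Admissible choices of $\Phi$ include $\|\xi\|^p$ for any norm, even a crystalline one, the sums $\sum_i|\xi_i|^{p_i}$ with any exponents $p_i>1$, and functions like $|\xi_1-\xi_2|^p+|\xi_1|^{\bar p}$ in the plane.
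As far as we know, the independence of $n$ is new for the $p$-Laplacian whenever $p\ne2$, and for general $\Phi$ the inequality is new in fixed dimension too.
The results are global and concern scalar equations. The examples of \cite{Gia,Mar} rule out an interior regularity theorem in the same generality.

The proof replaces the truncation of the values of $u$ by a truncation of its slopes.
We compare $u$ with the function $v$ which is nearest to it in $L^2(\Omega,\mu)$ under the constraint $\Phi(\nabla v)\le\lambda$.
Like the Lipschitz truncations of \cite{AF,ABT}, the function $v$ agrees with $u$ outside a small set.
The decisive point is that its energy does not exceed that of $u$, with no multiplicative constant.
Inequality \eqref{cz} then follows from the minimality of $u$, without any regularity theory for equation \eqref{eq}.

The ingredients of this argument have a history.
Invariance of convex sets under resolvents, and its link with projections that decrease an energy, are found in the work of Brezis and Stampacchia \cite{BrSt} and Brezis \cite[Chapter~IV]{Bre}.
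The decrease of the energy is derived here from Bochner's identity, and it is a relative of the ``five gradients inequality'' of \cite{DMSV}.
Affine barriers in convex domains come from the Hilbert--Haar theory.
The idea of obtaining a dimension-free Calder\'on--Zygmund decomposition from a variational inequality is due to Ouyang, Spector and Stockdale \cite{OSS}, who used an obstacle problem to prove weak type bounds for Riesz transforms. Gaussian versions are given in \cite{CCLZ,GM}.

Section~\ref{spaces} collects notation and an approximation lemma.
The rearrangement estimate and inequality \eqref{cz} are proved in Section~\ref{main}, and are carried over to evolution equations in Section~\ref{parabolic}.
Section~\ref{plaplace} gives a sharper estimate for the $p$-Laplacian, and identifies the optimal space for $\nabla u$ when $\lgn_pu\in L^q\RG$ and $q>\max\{2,p'\}$.

\section{Function spaces}\label{spaces}

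\head{Measures}
Throughout, $\Omega\subset\rn$ is nonempty, open and convex, $V\colon\Omega\to\R$ is convex, and $\d\mu=e^{-V}\d x$ is a finite measure on $\Omega$.
As is well known, the finiteness of $\mu$ implies that
\begin{equation}\label{Vbelow}
 V(x)\ge a|x|-b\quad\text{for $x\in\Omega$,}
\end{equation}
for some $a>0$ and $b\in\R$.
Hence the density of $\mu$ is bounded, and Lipschitz functions belong to $L^2(\mu)$.

\head{Rearrangements}
Let $(\RR,\nu)$ be a finite non-atomic measure space, and let $\phi\in L^1(\RR,\nu)$. We set
\[
 \phi^*(s)=\inf\{t\ge0:\nu(\{|\phi|>t\})\le s\}\quad\text{and}\quad\phi^{**}(s)=\frac1s\int_0^s\phi^*(r)\,\d r
 \quad\text{for $s\in(0,\infty)$.}
\]
Thus $\phi^*(s)=0$ for $s\ge\nu(\RR)$. For every $s>0$,
\begin{gather}
 \int_E|\phi|\,\d\nu\le s\,\phi^{**}(s)\quad\text{if $\nu(E)\le s$,}\label{r1}\\
 \int_\RR\bigl(|\phi|-\phi^*(s)\bigr)_+\d\nu=s\bigl(\phi^{**}(s)-\phi^*(s)\bigr),\label{r2}\\
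 \phi^{**}(s)\le t+\frac1s\int_\RR(|\phi|-t)_+\,\d\nu\quad\text{for $t\ge0$.}\label{r3}
\end{gather}

\head{Rearrangement-invariant spaces}
We follow \cite{BS}.
A rearrangement-invariant space $X(\RR,\nu)$ has a representation space $X(0,\nu(\RR))$, and $\|\phi\|_{X(\RR,\nu)}=\|\phi^*\|_{X(0,\nu(\RR))}$.
By the Hardy--Littlewood--P\'olya principle, $\phi^{**}\le\psi^{**}$ implies $\|\phi\|_X\le\|\psi\|_X$.
Functions on $(0,\nu(\RR))$ are extended by $0$ to $(0,\infty)$.
The space $X$ has \emph{positive lower Boyd index} if there are $C>0$ and $\alpha\in(0,1]$ such that
\begin{equation}\label{boyd}
 \|g(\tau\,\cdot)\|_{X(0,\nu(\RR))}\le C\tau^{-\alpha}\|g\|_{X(0,\nu(\RR))}\quad\text{for $\tau\ge1$ and $g\in X(0,\nu(\RR))$.}
\end{equation}
For $X=L^q$ with $q\in[1,\infty)$, this holds with $C=1$ and $\alpha=1/q$.

\head{Young functions}
The function $\Phi\colon\rn\to[0,\infty)$ is always convex and even, vanishes only at $0$, and fulfills \eqref{growth}.
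Its conjugate is $\tPhi(\eta)=\sup_\xi\{\xi\cdot\eta-\Phi(\xi)\}$.
We denote by $\partial\Phi$ its subdifferential, and by $\Phi'(\eta;\zeta)$ its one-sided derivative at $\eta$ in the direction $\zeta$.
Condition \eqref{growth} yields
\begin{equation}\label{double}
 \Phi(\xi+\eta)\le2^{\bar p-1}\bigl(\Phi(\xi)+\Phi(\eta)\bigr)\quad\text{and}\quad\Phi(\theta\xi)\le\theta^p\Phi(\xi)\quad\text{for $\theta\in[0,1]$.}
\end{equation}
Set $p'=p/(p-1)$. Young's inequality for $\theta\xi$ and $\eta$, with $\theta^{p-1}=\varepsilon$, then gives
\begin{equation}\label{young}
 |\xi\cdot\eta|\le\varepsilon\,\Phi(\xi)+\varepsilon^{1-p'}\tPhi(\eta)\quad\text{for $\varepsilon\in(0,1]$.}
\end{equation}

\head{Sobolev classes}
The symbol $\WW$ has one of two meanings.
In the \emph{natural case}, $\WW$ is the set of all $u\in W^{1,1}_{\rm loc}(\Omega)$ such that $\Phi(\nabla u)\in L^1(\mu)$.
In the \emph{Dirichlet case}, we assume that $V=0$, so that $\Omega$ is bounded, and we also require that the extension of $u$ by $0$ belong to $W^{1,1}(\rn)$.
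All statements cover both cases, unless otherwise specified.
By \eqref{double}, $\WW$ is a linear space. It is stable under the truncations $T_ku=\max\{-k,\min\{u,k\}\}$.

Given $t\ge0$, we define a convex functional on $L^2(\mu)$ by
\[
 \EE_t(u)=\int_\Omega\bigl(\Phi(\nabla u)-t\bigr)_+\d\mu\quad\text{if $u\in\WW$,}
\]
and $\EE_t(u)=\infty$ otherwise.
A bound for $\EE_t(u)$ entails a bound for $\nabla u$ in $L^p(\mu)$. Weak compactness and convexity therefore show that $\EE_t$ is lower semicontinuous on $L^2(\mu)$.

\begin{lemma}\label{density}
Let $u\in\WW\cap L^2(\mu)$ and $t\ge0$.
There exist functions $u_k\in C^\infty_c(\rn)$, with supports in $\Omega$ in the Dirichlet case, such that $u_k\to u$ in $L^2(\mu)$ and $\limsup_k\EE_t(u_k)\le\EE_t(u)$.
\end{lemma}

\begin{proof}
We may assume that $0\in\Omega$. A diagonal argument allows us to proceed by successive approximations.

Consider the natural case.
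On replacing $u$ with $T_ku$, we may assume that $u$ is bounded.
On multiplying by cut-off functions, and using \eqref{double} and dominated convergence, we may also assume that $u$ vanishes outside a ball.
For $\varrho\in(0,1)$, the function $u_\varrho(x)=u(\varrho x)$ is defined in $\varrho^{-1}\Omega$, which contains a uniform neighborhood of $\Omega$.
The convexity of $V$ gives
\[
 V(y/\varrho)\ge V(y)-(\varrho^{-1}-1)\bigl(V(0)-\inf V\bigr)\quad\text{for $y\in\varrho\Omega$.}
\]
A change of variables then shows that $\limsup_{\varrho\to1}\EE_t(u_\varrho)\le\EE_t(u)$. Also, $u_\varrho\to u$ in $L^2(\mu)$.
The function $(\Phi(\nabla u_\varrho)-t)_+$ is Lebesgue integrable in a uniform neighborhood of $\Omega$, and the density of $\mu$ is bounded.
By Jensen's inequality, the mollifications of $u_\varrho$, extended by $0$, approximate $u_\varrho$ in the required sense.

In the Dirichlet case, it suffices to mollify the functions $\varrho\,u(x/\varrho)$, which have compact support in $\Omega$.
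\end{proof}

\section{Rearrangement estimate for the gradient, and Calder\'on--Zygmund inequalities}\label{main}

Let $F\colon\Omega\to\rn$ be a measurable function such that $\tPhi(F)\in L^1(\mu)$.
By a \emph{solution} to equation \eqref{eq} we mean a minimizer in $\WW$ of the functional
\[
 J(u)=\int_\Omega\bigl(\Phi(\nabla u)-F\cdot\nabla u\bigr)\,\d\mu .
\]
If $\Phi$ is differentiable, this is the usual notion of weak solution.
Solutions exist by the direct method. They need not be unique, and the results below apply to each of them.
We set
\[
 \kappa_0=2^{(\bar p+1)p'}\quad\text{and}\quad\kappa=\kappa_0+4.
\]
Our basic estimate is a rearranged good-$\lambda$ inequality, in the sense of \cite{BK}.
Its essential feature is that $\kappa$ does not depend on the ratio $s/r$.

\begin{theorem}[Rearrangement estimate for $\Phi(\nabla u)$]\label{T:rearr}
Let $u$ be a solution to equation \eqref{eq}. Then
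\begin{equation}\label{key}
 \Phi(\nabla u)^{**}(r)\le\kappa\,\Phi(\nabla u)^{**}(s)+4\Bigl(\frac sr\Bigr)^{p'}\tPhi(F)^{**}(s)\quad\text{for $0<r\le s<\infty$.}
\end{equation}
\end{theorem}

The main result of the paper follows by iteration.

\begin{theorem}[Dimension-free Calder\'on--Zygmund inequality]\label{T:cz}
Let $u$ be a solution to equation \eqref{eq}. Then
\begin{equation}\label{czq}
 \|\Phi(\nabla u)\|_{L^q(\Omega,\mu)}\le\kappa^{2p'q}\,\|\tPhi(F)\|_{L^q(\Omega,\mu)}\quad\text{for $q\in[1,\infty)$.}
\end{equation}
More generally, if $X(\Omega,\mu)$ is a rearrangement-invariant space satisfying \eqref{boyd}, then
\begin{equation}\label{czX}
 \|\Phi(\nabla u)\|_{X(\Omega,\mu)}\le C\kappa^{2p'/\alpha}\,\|\tPhi(F)\|_{X(\Omega,\mu)}.
\end{equation}
\end{theorem}

For example, if $\lgn_pu=\dv_{\gamma_n}(|G|^{p-2}G)$, then
\[
 \|\nabla u\|_{L^q\RG}\le c(p,q)\,\|G\|_{L^q\RG}\quad\text{for $1<p\le q<\infty$.}
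\]
The same bound holds for the Euclidean $p$-Laplacian in every bounded convex domain, under either Dirichlet or Neumann conditions.
It also holds in $\rn$, since the gradients of the Dirichlet solutions in expanding balls converge weakly to the gradient of the solution in $\rn$.

Theorem~\ref{T:rearr} rests on the properties of a projection.
Given $\lambda>0$, let
\[
 K=\{\xi\in\rn:\Phi(\xi)\le\lambda\}\quad\text{and}\quad\CC_\lambda=\{v\in\WW:\nabla v\in K\text{ a.e.\ in }\Omega\}.
\]
The support function $|x|_K=\max_{\xi\in K}\xi\cdot x$ is a norm.
As $\Omega$ is convex, $\CC_\lambda$ consists of the functions which are $1$-Lipschitz for this norm and, in the Dirichlet case, vanish on $\partial\Omega$.
It is a closed convex subset of $L^2(\mu)$.
We denote by $\Pi_\lambda$ the nearest point projection of $L^2(\mu)$ onto $\CC_\lambda$.

\begin{proposition}\label{P:proj}
Let $u\in\WW\cap L^2(\mu)$ and $\lambda>0$. Set $v=\Pi_\lambda u$ and $E=\{u\ne v\}$. Then
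\begin{gather}
 \EE_t(v)\le\EE_t(u)\quad\text{for $t\ge0$,}\label{pa}\\
 (\lambda-t)\,\mu(E)\le\EE_t(u)\quad\text{for $t\in[0,\lambda)$,}\label{pb}\\
 \int_\Omega\Phi'(\nabla v;\nabla u-\nabla v)\,\d\mu\ge0.\label{pc}
\end{gather}
\end{proposition}

The convexity of $V$ and $\Omega$ enters the proof of \eqref{pa} through the next lemma.

\begin{lemma}\label{L:bochner}
Let $U\in C^{1,1}(\rn)$ be a convex function such that $\d\nu=e^{-U}\d x$ is a finite measure.
Let $\Psi,H\in C^2(\rn)$ be nonnegative, even, convex functions with bounded Hessians.
Assume that $\nabla^2\Psi$ is uniformly positive definite, and that $\nabla H(\xi)$ is a nonnegative multiple of $\nabla\Psi(\xi)$ for every $\xi\in\rn$.
Given $u\in C^\infty_c(\rn)$, let $v$ be the minimizer in $W^{1,2}(\rn,\nu)$ of
\begin{equation}\label{pen}
 \int_\rn\Bigl(\tfrac12(v-u)^2+\Psi(\nabla v)\Bigr)\d\nu .
\end{equation}
Then $\int_\rn H(\nabla v)\,\d\nu\le\int_\rn H(\nabla u)\,\d\nu$.
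\end{lemma}

Proposition~\ref{P:proj} will be used in the following form, where $u$ need not be a solution.

\begin{lemma}\label{L:gap}
Let $u$, $\lambda$, $v$ and $E$ be as in Proposition~\ref{P:proj}, and let $\varepsilon\in(0,1]$. Then
\begin{equation}\label{gap}
 \frac12\int_{\{\Phi(\nabla u)>\kappa_0\lambda\}}\Phi(\nabla u)\,\d\mu
 \le J(u)-J(v)+\int_E\Bigl(\varepsilon\,\Phi(\nabla u)+\varepsilon\lambda+2\varepsilon^{1-p'}\tPhi(F)\Bigr)\d\mu .
\end{equation}
\end{lemma}

We now prove these statements, beginning with the auxiliary ones.

\begin{proof}[Proof of Lemma~\ref{L:bochner}]
Set $A=\nabla\Psi(\nabla v)$ and $B=\nabla H(\nabla v)$. Both fields belong to $L^2(\nu)$.
The Euler equation of \eqref{pen} is
\begin{equation}\label{euler}
 \dv_\nu A=v-u .
\end{equation}
In particular, $\dv A\in L^2_{\rm loc}(\rn)$.
Since $\nabla^2\Psi$ is bounded and uniformly positive definite, the method of difference quotients shows that $v\in W^{2,2}_{\rm loc}(\rn)$.
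Write $S=\nabla^2v$, $M=\nabla^2\Psi(\nabla v)$ and $N=\nabla^2H(\nabla v)$.
The Jacobian matrices of $A$ and $B$ are $DA=MS$ and $DB=NS$. Hence
\begin{equation}\label{traces}
 \tr(DA\,DB)=|N^{1/2}SM^{1/2}|^2\ge0\quad\text{and}\quad\tr(DA\,DA)=|M^{1/2}SM^{1/2}|^2\ge c|S|^2
\end{equation}
for some $c>0$, where $|\cdot|$ is the Hilbert--Schmidt norm.

Bochner's identity states that
\begin{equation}\label{bochner}
 \int_\rn\dv_\nu A\,\dv_\nu Z\,\d\nu=\int_\rn\bigl(\tr(DA\,DZ)+\nabla^2U\,A\cdot Z\bigr)\d\nu
\end{equation}
for every compactly supported $Z\in W^{1,2}(\rn;\rn)$.
For smooth $A$, it follows from two integrations by parts and the formula $\partial_j\dv_\nu A=\dv_\nu(\partial_jA)-\nabla\partial_jU\cdot A$.
It extends to $A\in W^{1,2}_{\rm loc}$ by mollification.

Let $\eta_R\in C^\infty_c(\rn)$ satisfy $0\le\eta_R\le1$, $\eta_R=1$ on $\{|x|\le R\}$ and $|\nabla\eta_R|\le1/R$, where $R\ge1$.
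Choose $Z=\eta_R^2A$ in \eqref{bochner}. By \eqref{euler}, \eqref{traces} and the convexity of $U$,
\[
 c\int_\rn\eta_R^2|S|^2\,\d\nu\le\int_\rn\bigl((v-u)^2+2|v-u||A|+2\eta_R|MS||A|\bigr)\d\nu .
\]
On absorbing the last term and letting $R\to\infty$, we find that $DA\in L^2(\nu)$.

Next, choose $Z=\eta_RB$. Since $B$ is a nonnegative multiple of $A$, we have $\nabla^2U\,A\cdot B\ge0$. Therefore
\[
 \int_\rn\eta_R\,B\cdot\nabla(u-v)\,\d\nu=\int_\rn\dv_\nu A\,\dv_\nu(\eta_RB)\,\d\nu\ge-\frac1R\int_\rn|DA||B|\,\d\nu .
\]
Thus $\int B\cdot\nabla(u-v)\,\d\nu\ge0$. The conclusion follows, because $H(\nabla u)\ge H(\nabla v)+B\cdot\nabla(u-v)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:proj}]
Step 1. We prove \eqref{pa} in the natural case, for $u\in C^\infty_c(\rn)$.

Define
\[
 V_k(x)=\inf_{y\in\Omega}\bigl\{V(y)+k|x-y|^2\bigr\}\quad\text{for $x\in\rn$,}
\]
and $\d\mu_k=e^{-V_k}\d x$.
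The functions $V_k$ are convex and of class $C^{1,1}$. They increase to $V$ in $\Omega$, and to $\infty$ outside $\overline\Omega$.
By \eqref{Vbelow}, $V_k(x)\ge a|x|-b-a^2/4$.
Hence $\mu\le\mu_k$, and $\int g\,\d\mu_k\to\int g\,\d\mu$ for every measurable $g$ with polynomial growth.

Choose smooth, even, nonnegative functions $\Phi_k$, each with a bounded and uniformly positive definite Hessian, such that $\Phi_k\to\Phi$ locally uniformly.
For instance, one can mollify the function $\inf_\eta\{\Phi(\eta)+k|\xi-\eta|^2\}$ and add $|\xi|^2/k$.
Set $\lambda_k=\max\{\lambda,\max_K\Phi_k\}$, so that $\lambda_k\to\lambda$.
Let $\psi_k$ be a smooth convex function such that $\psi_k(\tau)=\tau/k$ for $\tau\le\lambda_k$ and $\psi_k'(\tau)=k$ for $\tau\ge\lambda_k+1/k$.
Let $v_k$ be the minimizer of \eqref{pen} with $\nu=\mu_k$ and $\Psi=\psi_k(\Phi_k)$.

Lemma~\ref{L:bochner} applies with $H=h(\Phi_k)$, where $h$ is any mollification of $\tau\mapsto(\tau-t)_+$.
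These mollifications converge uniformly. Consequently,
\begin{equation}\label{s1}
 \limsup_{k\to\infty}\int_\rn\bigl(\Phi_k(\nabla v_k)-t\bigr)_+\d\mu_k\le\lim_{k\to\infty}\int_\rn\bigl(\Phi_k(\nabla u)-t\bigr)_+\d\mu_k=\EE_t(u).
\end{equation}

Extend $v$ to a function on $\rn$ which is $1$-Lipschitz for $|\cdot|_K$. Its gradient lies in $K$, so that $\psi_k(\Phi_k(\nabla v))\le\lambda_k/k$.
The minimality of $v_k$ gives
\begin{equation}\label{s2}
 \limsup_{k\to\infty}\int_\rn\Bigl(\tfrac12(v_k-u)^2+\psi_k\bigl(\Phi_k(\nabla v_k)\bigr)\Bigr)\d\mu_k\le\tfrac12\|v-u\|^2_{L^2(\mu)} .
\end{equation}
Since $\psi_k(\tau)\ge k(\tau-\lambda_k-1/k)_+$ for $\tau\ge0$, we infer that
\begin{equation}\label{s3}
 \lim_{k\to\infty}\int_\rn\bigl(\Phi_k(\nabla v_k)-\lambda\bigr)_+\d\mu_k=0 .
\end{equation}

Fix $R$ such that $\Phi(\xi)>2\lambda$ if $|\xi|=R$.
For large $k$, convexity yields $\Phi_k(\xi)-\lambda\ge\lambda|\xi|/R$ if $|\xi|\ge R$.
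Set $\xi_k=\chi_{\{|\nabla v_k|\le R\}}\nabla v_k$. By \eqref{s3}, $\nabla v_k-\xi_k\to0$ in $L^1(\mu)$.
By \eqref{s2}, along a subsequence, $v_k$ and $\xi_k$ converge weakly in $L^2(\mu)$.
If $\hat v$ is the limit of $v_k$, then the limit of $\xi_k$ is $\nabla\hat v$, since the density of $\mu$ is locally bounded away from $0$.
Weak lower semicontinuity and the uniform convergence of $\Phi_k$ on $\{|\xi|\le R\}$ show that
\begin{equation}\label{s4}
 \EE_t(\hat v)\le\liminf_{k\to\infty}\int_\Omega\bigl(\Phi(\xi_k)-t\bigr)_+\d\mu\le\liminf_{k\to\infty}\int_\rn\bigl(\Phi_k(\nabla v_k)-t\bigr)_+\d\mu_k\quad\text{for $t\ge0$.}
\end{equation}
The choice $t=\lambda$ and \eqref{s3} give $\hat v\in\CC_\lambda$.
By \eqref{s2}, $\|\hat v-u\|_{L^2(\mu)}\le\|v-u\|_{L^2(\mu)}$. Hence $\hat v=v$, and \eqref{pa} follows from \eqref{s1} and \eqref{s4}.

\smallskip
Step 2. In the natural case, inequality \eqref{pa} extends to every $u\in\WW\cap L^2(\mu)$ by Lemma~\ref{density}, because $\Pi_\lambda$ is continuous and $\EE_t$ is lower semicontinuous on $L^2(\mu)$.

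\smallskip
Step 3. We prove \eqref{pa} in the Dirichlet case.
The set
\[
 \BB=\{\phi\in\WW\cap L^2(\Omega):\EE_t(\phi)\le\EE_t(u)\}
\]
is closed and convex in $L^2(\Omega)$, and contains $u$.
Let $z$ be the unique point of $\BB$ nearest to $v$. We have to show that $z=v$.

Let $d$ be the distance from $\rn\setminus\Omega$ in the norm $|\cdot|_K$. Then $d\in\CC_\lambda$ and $|v|\le d$.
Let $l$ be the distance, in the same norm, from a closed half-space disjoint from $\Omega$.
The function $l$ is affine in $\Omega$, and $l\ge d$.
Since $(z-l)_+\in W^{1,1}(\rn)$ vanishes outside $\Omega$, we have
\[
 \int_{\{z>l\}}(\nabla z-\nabla l)\,\d x=0 .
\]
By Jensen's inequality, $\min\{z,l\}\in\BB$.
As $v\le l$, this function is not farther from $v$ than $z$ is. Hence $z\le l$, and similarly $z\ge-l$.
Since $\Omega$ is convex, $d$ is the infimum of countably many such functions $l$. Thus $|z|\le d$.

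Let $\hat z$ be the projection of $z$ in the natural case, that is, with no boundary condition.
The function $\max\{-d,\min\{\hat z,d\}\}$ is $1$-Lipschitz for $|\cdot|_K$, and it is not farther from $z$ than $\hat z$ is.
Therefore $|\hat z|\le d$, and $\hat z\in\CC_\lambda$.
By Step 2, $\hat z\in\BB$.
The projection in the natural case is a contraction and fixes $v$, so that $\|\hat z-v\|_{L^2}\le\|z-v\|_{L^2}$.
It follows that $z=\hat z\in\CC_\lambda$.

The variational inequalities that characterize $v$ and $z$ now give
\[
 \int_\Omega(u-v)(z-v)\,\d x\le0\quad\text{and}\quad\int_\Omega(v-z)(u-z)\,\d x\le0 .
\]
Their sum reads $\|z-v\|^2_{L^2}\le0$.

\smallskip
Step 4. We prove \eqref{pb}. Assume first that $u$ is continuous. We claim that
\begin{equation}\label{eikonal}
 \Phi(\nabla v)=\lambda\quad\text{a.e.\ in $E$.}
\end{equation}
Suppose that $v$ is differentiable at a point $x_0\in E$, and that $\Phi(\nabla v(x_0))<\lambda$. By symmetry, we may assume that $u(x_0)>v(x_0)$.
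The vector $\nabla v(x_0)$ is interior to $K$.
Hence there is a closed ball $B\subset\Omega$, centered at $x_0$, such that $u>v$ in $B$ and $v(x)>v(x_0)-|x-x_0|_K$ on $\partial B$.
Replace $v$ in $B$ with
\[
 \hat v(x)=\max\bigl\{v(x),\,v(x_0)+\delta-|x-x_0|_K\bigr\}.
\]
If $\delta>0$ is small, then $\hat v=v$ near $\partial B$, and the modified function belongs to $\CC_\lambda$.
Moreover, $v\le\hat v\le v+\delta\le u$ in $B$, and $\hat v>v$ near $x_0$.
The modified function is thus nearer to $u$ than $v$ is. This contradiction proves \eqref{eikonal}.

By \eqref{eikonal} and \eqref{pa}, $(\lambda-t)\mu(E)\le\EE_t(v)\le\EE_t(u)$.
For a general $u$, let $u_k$ be as in Lemma~\ref{density}.
Then $u_k-\Pi_\lambda u_k\to u-v$ in $L^2(\mu)$, whence $\mu(E)\le\liminf_k\mu(\{u_k\ne\Pi_\lambda u_k\})$. Inequality \eqref{pb} follows.

\smallskip
Step 5. We prove \eqref{pc}.
For $\theta\in(0,1]$, the projection of $v+\theta(u-v)$ is again $v$. By \eqref{pa} with $t=0$,
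\[
 \int_\Omega\frac{\Phi\bigl(\nabla v+\theta(\nabla u-\nabla v)\bigr)-\Phi(\nabla v)}{\theta}\,\d\mu\ge0 .
\]
As $\theta\downarrow0$, the integrand decreases to $\Phi'(\nabla v;\nabla u-\nabla v)$, and monotone convergence applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:gap}]
Define
\[
 R(\xi,\eta)=\Phi(\xi)-\Phi(\eta)-\Phi'(\eta;\xi-\eta)\quad\text{for $\xi,\eta\in\rn$.}
\]
By convexity, $R\ge0$.
Assume that $\Phi(\eta)\le\lambda$ and $\Phi(\xi)>\kappa_0\lambda$, and set $\theta=(\lambda/\Phi(\xi))^{1/p}$.
Convexity and \eqref{double} yield
\[
 \Phi(\eta)+\Phi'(\eta;\xi-\eta)\le\frac{\Phi\bigl((1-\theta)\eta+\theta\xi\bigr)}{\theta}
 \le\frac{2^{\bar p}\lambda}{\theta}=2^{\bar p}\Bigl(\frac{\lambda}{\Phi(\xi)}\Bigr)^{1/p'}\Phi(\xi)\le\tfrac12\Phi(\xi).
\]
Hence $R(\xi,\eta)\ge\frac12\Phi(\xi)$. By \eqref{pc}, and since $\nabla u=\nabla v$ a.e.\ outside $E$,
\begin{align*}
 \frac12\int_{\{\Phi(\nabla u)>\kappa_0\lambda\}}\Phi(\nabla u)\,\d\mu
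 &\le\int_\Omega R(\nabla u,\nabla v)\,\d\mu\le\int_\Omega\bigl(\Phi(\nabla u)-\Phi(\nabla v)\bigr)\d\mu\\
 &=J(u)-J(v)+\int_EF\cdot(\nabla u-\nabla v)\,\d\mu .
\end{align*}
It remains to apply \eqref{young} to $F\cdot\nabla u$ and to $F\cdot\nabla v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rearr}]
Set $G=\Phi(\nabla u)$ and $D=\tPhi(F)$. Fix $0<r\le s$ and $\lambda>G^{**}(s)$.
Let $u_k=T_ku$, $v_k=\Pi_\lambda u_k$ and $E_k=\{u_k\ne v_k\}$. Note that $\Phi(\nabla u_k)$ increases to $G$.
Inequality \eqref{pb} with $t=G^*(s)$, together with \eqref{r2}, gives
\begin{equation}\label{small}
 \bigl(\lambda-G^*(s)\bigr)\mu(E_k)\le s\bigl(G^{**}(s)-G^*(s)\bigr),\quad\text{whence}\quad\mu(E_k)\le s.
\end{equation}
Since $u$ is a minimizer, $J(v_k)\ge J(u)$. Lemma~\ref{L:gap} and \eqref{r1} then imply that
\[
 \frac12\int_{\{\Phi(\nabla u_k)>\kappa_0\lambda\}}\Phi(\nabla u_k)\,\d\mu\le J(u_k)-J(u)+2s\bigl(\varepsilon\lambda+\varepsilon^{1-p'}D^{**}(s)\bigr).
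\]
By dominated convergence, $J(u_k)\to J(u)$. Therefore
\begin{equation}\label{tail}
 \int_{\{G>\kappa_0\lambda\}}G\,\d\mu\le4s\bigl(\varepsilon\lambda+\varepsilon^{1-p'}D^{**}(s)\bigr)\quad\text{for $\varepsilon\in(0,1]$.}
\end{equation}
Choose $\varepsilon=r/s$, and use \eqref{r3} at the point $r$ with $t=\kappa_0\lambda$. We obtain
\[
 G^{**}(r)\le(\kappa_0+4)\lambda+4\Bigl(\frac sr\Bigr)^{p'}D^{**}(s).
\]
Inequality \eqref{key} follows on letting $\lambda\downarrow G^{**}(s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cz}]
Let $G$ and $D$ be as above, and set $N=\kappa^{2/\alpha}$.
Applying \eqref{key} $j$ times, with ratio $s/r=N$, we get
\[
 G^{**}(r)\le\kappa^jG^{**}(N^jr)+4N^{p'}\sum_{k=1}^j\kappa^{k-1}D^{**}(N^kr)\quad\text{for $r>0$.}
\]
The first term on the right-hand side is at most $(\kappa/N)^j\|G\|_{L^1(\mu)}/r$, which tends to $0$ as $j\to\infty$.
Hence $G^{**}\le g^{**}$, where $g$ is the non-increasing function
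\[
 g(r)=4N^{p'}\sum_{k=1}^\infty\kappa^{k-1}D^*(N^kr).
\]
By the Hardy--Littlewood--P\'olya principle and \eqref{boyd},
\[
 \|G\|_X\le\|g\|_X\le4CN^{p'}\|D\|_X\sum_{k=1}^\infty\kappa^{-k-1}\le CN^{p'}\|D\|_X .
\]
This is \eqref{czX}, and \eqref{czq} is a special case.
\end{proof}

\section{Calder\'on--Zygmund inequalities for evolution equations}\label{parabolic}

The map $u\mapsto u-\Pi_\lambda u$ is the gradient of a convex functional on $L^2(\mu)$.
For this reason, the argument of Section~\ref{main} also applies to the problem
\begin{equation}\label{par}
 \partial_\tau u=\dv_\mu\bigl(\nabla\Phi(\nabla u)-F\bigr)\quad\text{in $Q=\Omega\times(0,T)$,}\qquad u(0)=0 .
\end{equation}
Here $T\in(0,\infty)$, and $\nabla$ acts on the space variables.
We equip $Q$ with the measure $\d\nu=\d\mu\,\d\tau$, and assume that $\tPhi(F)\in L^1(Q,\nu)$.

Let $u\in C([0,T];L^2(\mu))$ be such that $u(0)=0$, $u(\tau)\in\WW$ for a.e.\ $\tau$, and $\Phi(\nabla u)\in L^1(Q,\nu)$.
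We call $u$ a \emph{solution} to \eqref{par} if there is a measurable field $A$, with $A\in\partial\Phi(\nabla u)$ a.e.\ in $Q$, such that
\begin{equation}\label{weakpar}
 \int_\Omega\bigl(u(\tau_2)-u(\tau_1)\bigr)\varphi\,\d\mu=-\int_{\tau_1}^{\tau_2}\!\!\int_\Omega(A-F)\cdot\nabla\varphi\,\d\mu\,\d\tau
\end{equation}
for all $0\le\tau_1<\tau_2\le T$ and $\varphi\in\WW\cap L^2(\mu)$.
The integrals converge, since $\tPhi(A)\le A\cdot\nabla u\le\Phi(2\nabla u)$.

\begin{theorem}[Parabolic Calder\'on--Zygmund inequality]\label{T:par}
Let $u$ be a solution to problem \eqref{par}.
Then inequalities \eqref{key}, \eqref{czq} and \eqref{czX} hold, with the same constants, with $(\Omega,\mu)$ replaced by $(Q,\nu)$.
\end{theorem}

For the parabolic $p$-Laplacian, the local estimates of \cite{AM} and the global estimates of \cite{Bog}, which also cover systems, assume that $p>2n/(n+2)$.
Theorem~\ref{T:par} holds for every $p>1$. Its bound is homogeneous, and is independent of $n$ and $T$.

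\begin{proof}[Proof of Theorem~\ref{T:par}]
Fix $\lambda>0$. Set $v(\tau)=\Pi_\lambda u(\tau)$ and $w=u-v$.
The functional $\mathcal D(\phi)=\frac12\|\phi-\Pi_\lambda\phi\|^2_{L^2(\mu)}$ is convex and continuously differentiable on $L^2(\mu)$, with gradient $\phi-\Pi_\lambda\phi$.
Denote by $[\,\cdot\,]_h(\tau)$ the mean value over $(\tau-h,\tau)$.
By convexity and \eqref{weakpar},
\[
 \mathcal D(u(\tau))-\mathcal D(u(\tau-h))\le\int_\Omega\bigl(u(\tau)-u(\tau-h)\bigr)w(\tau)\,\d\mu=-h\int_\Omega[A-F]_h(\tau)\cdot\nabla w(\tau)\,\d\mu
\]
for a.e.\ $\tau\in(h,T)$.
Divide by $h$, integrate over $(h,T)$, and let $h\to0$.
The left-hand side tends to $\mathcal D(u(T))-\mathcal D(0)\ge0$.
On the right-hand side, $[A-F]_h\to A-F$ a.e., and
\[
 \bigl|[A-F]_h\cdot\nabla w\bigr|\le2\Phi(\nabla w)+\bigl[\tPhi(A)+\tPhi(F)\bigr]_h
\]
by Young's and Jensen's inequalities.
These majorants converge in $L^1(Q,\nu)$, so that we may pass to the limit. We obtain $\int_Q(A-F)\cdot\nabla w\,\d\nu\le0$.
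Since $A\cdot\nabla w\ge\Phi(\nabla u)-\Phi(\nabla v)$, it follows that
\begin{equation}\label{parmin}
 \int_0^T\bigl(J_\tau(u(\tau))-J_\tau(v(\tau))\bigr)\,\d\tau\le0,
\end{equation}
where $J_\tau$ is the functional $J$ with datum $F(\cdot,\tau)$.

Now take rearrangements with respect to $\nu$, and let $\lambda>\Phi(\nabla u)^{**}(s)$.
Integrate \eqref{pb} in time, with $t=\Phi(\nabla u)^*(s)$. As in \eqref{small}, this gives $\nu(\{u\ne v\})\le s$.
Integrating \eqref{gap} in time, and using \eqref{parmin} and \eqref{r1}, we arrive at \eqref{tail} on $(Q,\nu)$.
Inequalities \eqref{key}, \eqref{czq} and \eqref{czX} were deduced from \eqref{tail} alone.
\end{proof}

\section{The $p$-Laplacian, and optimal gradient bounds in the Gauss space}\label{plaplace}

In this section $\Phi(\xi)=|\xi|^p/p$, with $p\in(1,\infty)$.
The uniform convexity of $\Phi$ allows us to remove the factor $\kappa$ from the rearrangement estimate.
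Set $m=\max\{2,p'\}$, so that $m'=\min\{2,p\}$, and define the Calder\'on type operator
\[
 S_mg(s)=\int_s^\infty\biggl(\frac1r\int_0^rg(\varrho)^m\,\d\varrho\biggr)^{1/m}\frac{\d r}{r}\quad\text{for $s>0$,}
\]
on nonnegative measurable functions $g$ on $(0,\infty)$.
The first result is a dimension-free estimate of the kind obtained in \cite{BCDKS} in the Euclidean space.

\begin{theorem}[Rearrangement estimate for the $p$-Laplacian]\label{T:p}
Let $u$ be a solution to equation \eqref{eq}. There is a constant $c$, depending only on $p$, such that
\begin{equation}\label{pF}
 |\nabla u|^{**}(s)^{p-1}\le c\,S_m\bigl(|F|^*\bigr)(s)\quad\text{for $s>0$.}
\end{equation}
In particular, $\||\nabla u|^{p-1}\|_{L^q(\Omega,\mu)}\le c\,q\,\|F\|_{L^q(\Omega,\mu)}$ for $q\in[2m,\infty)$, and
\[
 |\nabla u|^*(s)^{p-1}\le c\,\|F\|_{L^\infty(\Omega)}\Bigl(1+\log\frac{\mu(\Omega)}{s}\Bigr)\quad\text{for $s\in(0,\mu(\Omega))$.}
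\]
\end{theorem}

We finally return to the Gauss space, and to data which are not in divergence form.
Given $u\in\WW$ and $f\in L^1\RG$, we write $-\lgn_pu=f$ if
\[
 \int_\rn|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,\d\gamma_n=\int_\rn f\varphi\,\d\gamma_n\quad\text{for every bounded $\varphi\in\WW$.}
\]
Let $I$ be the Gaussian isoperimetric function, defined by $I(\gamma_1((t,\infty)))=(2\pi)^{-1/2}e^{-t^2/2}$, and let $\ell(r)=1+\log_+(1/r)$.
Recall that $I(r)$ is equivalent to $r\sqrt{\ell(r)}$ on $(0,\frac12]$, up to absolute constants.
We set
\[
 f_I(r)=\frac{\chi_{(0,1/2)}(r)}{I(r)}\int_0^rf^*(\varrho)\,\d\varrho,
\]
and we endow the Zygmund space $L^q(\log L)^{q/2}\RG$ with the norm $\|\sqrt\ell\,\phi^*\|_{L^q(0,1)}$.
The next theorem complements the gradient estimate of \cite{CMP} above the energy space, for every $p$.

\begin{theorem}[Optimal gradient bound for $\lgn_p$]\label{T:gauss}
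Assume that $-\lgn_pu=f$. Then
\begin{equation}\label{pf}
 |\nabla u|^{**}(s)^{p-1}\le c\,S_m(f_I)(s)\quad\text{for $s>0$,}
\end{equation}
where $c$ depends only on $p$. If $q\in(m,\infty)$, then
\begin{equation}\label{emb}
 \bigl\||\nabla u|^{p-1}\bigr\|_{L^q(\log L)^{q/2}\RG}\le c\,\|\lgn_pu\|_{L^q\RG},
\end{equation}
where $c$ depends only on $p$ and $q$.
The space on the left-hand side of \eqref{emb} is the smallest rearrangement-invariant space for which such an inequality holds.
\end{theorem}

Both theorems are consequences of the following lemma.

\begin{lemma}\label{L:p}
Let $u\in\WW$, and let $g\ge0$ be a measurable function on $(0,\infty)$. Assume that
\begin{equation}\label{hyp}
 \int_\Omega|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,\d\mu\le\|g\|_{L^m(0,s)}\|\nabla\varphi\|_{L^{m'}(\mu)}
\end{equation}
whenever $s>0$, the function $\varphi\in\WW$ is bounded, and $\mu(\{\varphi\ne0\})\le s$.
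Then $(|\nabla u|^{**})^{p-1}\le c\,S_mg$, where $c$ depends only on $p$.
\end{lemma}

\begin{proof}
In this proof, $c$ denotes positive constants depending only on $p$.
Set $\Theta(s)=s^{-1/m}\|g\|_{L^m(0,s)}$. We may assume that $\Theta$ is finite-valued.
Fix $s>0$ and $\sigma>|\nabla u|^{**}(s)$ such that $\mu(\{|\nabla u|=\sigma\})=0$. This excludes only countably many values of $\sigma$.

Let $\Pi$ be the projection onto $\{v\in\WW:|\nabla v|\le\sigma\}$.
This set is of the form $\CC_\lambda$ for each of the integrands $|\xi|^\beta$ with $\beta\in(1,p]$.
On applying \eqref{pb} to these integrands and letting $\beta\to1$, we get
\begin{equation}\label{pb1}
 (\sigma-t)\,\mu(\{\phi\ne\Pi\phi\})\le\int_\Omega(|\nabla\phi|-t)_+\,\d\mu\quad\text{for $\phi\in\WW\cap L^2(\mu)$ and $t\in[0,\sigma)$.}
\end{equation}
Let $u_k=T_ku$, $v_k=\Pi u_k$, $w_k=u_k-v_k$ and $E_k=\{w_k\ne0\}$.
The function $T_kv_k$ is not farther from $u_k$ than $v_k$ is. Hence $|v_k|\le k$, and $w_k$ is bounded.

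The choice $\phi=u_k$ and $t=|\nabla u|^*(s)$ in \eqref{pb1} gives $\mu(E_k)\le s$, as in \eqref{small}.
Next, choose $\phi=v_k+\theta w_k$, let $\theta\downarrow0$, divide by $\sigma-t$, and let $t\uparrow\sigma$.
We obtain $\mu(E_k)\le\mu(\{|\nabla v_k|=\sigma\})$.
But $|\nabla v_k|=|\nabla u_k|\ne\sigma$ a.e.\ outside $E_k$. Therefore $|\nabla v_k|=\sigma$ a.e.\ in $E_k$.

The field $\mathcal A(\xi)=|\xi|^{p-2}\xi$ satisfies the standard inequality
\[
 \bigl(\mathcal A(\xi)-\mathcal A(\eta)\bigr)\cdot(\xi-\eta)\ge c\,(|\eta|+|\xi-\eta|)^{p-2}|\xi-\eta|^2 .
\]
By \eqref{pc}, $\int\mathcal A(\nabla v_k)\cdot\nabla w_k\,\d\mu\ge0$.
Moreover, $\mathcal A(\nabla u_k)\to\mathcal A(\nabla u)$ in $L^{p'}(\mu)$, and $\nabla w_k$ is bounded in $L^p(\mu)$.
Set $\omega_k=s^{-1/m'}\|\nabla w_k\|_{L^{m'}(\mu)}$. Assumption \eqref{hyp} then yields
\begin{equation}\label{osc}
 c\int_{E_k}(\sigma+|\nabla w_k|)^{p-2}|\nabla w_k|^2\,\d\mu\le\int_\Omega\mathcal A(\nabla u_k)\cdot\nabla w_k\,\d\mu\le s\,\Theta(s)\,\omega_k+o(1)
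\end{equation}
as $k\to\infty$.

The expression $(\sigma+z)^{p-2}z^2$ is a convex function of $z^{m'}$ for $z\ge0$.
Indeed, with $\zeta=z/(\sigma+z)$, its derivative with respect to $z^{m'}$ equals
\[
 (\sigma+z)^{p-2}\bigl(1+\tfrac{p-2}{2}\zeta\bigr)\quad\text{if $p\ge2$,}\qquad\tfrac1p\,\zeta^{2-p}\bigl(2-(2-p)\zeta\bigr)\quad\text{if $p<2$,}
\]
and both functions are non-decreasing in $z$.
Since $\mu(E_k)\le s$, Jensen's inequality shows that the first integral in \eqref{osc} is at least $s(\sigma+\omega_k)^{p-2}\omega_k^2$.
Thus, any limit point $\omega$ of the bounded sequence $\{\omega_k\}$ satisfies
\[
 (\sigma+\omega)^{p-2}\omega\le c\,\Theta(s).
\]
On the other hand, $\int(|\nabla u_k|-\sigma)_+\d\mu\le\int|\nabla w_k|\,\d\mu\le s\omega_k$.
By \eqref{r3}, $|\nabla u|^{**}(s/2)\le\sigma+2\omega$.
Since $(\sigma+2\omega)^{p-1}-\sigma^{p-1}\le c\,(\sigma+\omega)^{p-2}\omega$, on letting $\sigma\downarrow|\nabla u|^{**}(s)$ we conclude that
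\[
 |\nabla u|^{**}(s/2)^{p-1}\le|\nabla u|^{**}(s)^{p-1}+c\,\Theta(s)\quad\text{for $s>0$.}
\]
Add these inequalities at the points $2^js$, $j\ge1$.
As $|\nabla u|^{**}$ vanishes at infinity, and $\Theta(r)\le2\Theta(r')$ for $r\le r'\le2r$, we obtain
\[
 |\nabla u|^{**}(s)^{p-1}\le c\sum_{j=1}^\infty\Theta(2^js)\le c\int_s^\infty\Theta(r)\,\frac{\d r}{r}=c\,S_mg(s).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:p}]
By the weak formulation of \eqref{eq}, H\"older's inequality and \eqref{r1}, condition \eqref{hyp} holds with $g=|F|^*$. This proves \eqref{pF}.
The two Hardy inequalities give
\[
 \|S_mg\|_{L^q(0,\infty)}\le q\Bigl(\frac{q}{q-m}\Bigr)^{1/m}\|g\|_{L^q(0,\infty)}\quad\text{for $q>m$.}
\]
Also, $S_m\chi_{(0,L)}(s)=m+\log(L/s)$ for $s\in(0,L)$. The remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:gauss}]
We use the Gaussian P\'olya--Szeg\H o inequality \cite{Ehr}, \cite[Lemma~3.3]{CiPi}: if $\psi\ge0$ belongs to $W^{1,m'}\RG$, then $\psi^*$ is locally absolutely continuous in $(0,1)$, and
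\[
 \|I\,(\psi^*)'\|_{L^{m'}(0,1)}\le\|\nabla\psi\|_{L^{m'}\RG}.
\]
Let $\varphi\in\WW$ be bounded, with $\gamma_n(\{\varphi\ne0\})\le s$, and set $s_0=\min\{s,\frac12\}$.
Let $M$ be a median of $\varphi$, with $M=0$ if $s\le\frac12$.
Each of the two functions $\psi=(\varphi-M)_\pm$ vanishes outside a set of measure at most $s_0$.
By the Hardy--Littlewood inequality and Fubini's theorem,
\[
 \int_\rn|f|\psi\,\d\gamma_n\le\int_0^{s_0}f^*\psi^*\,\d r=\int_0^{s_0}f_I\,I\,|(\psi^*)'|\,\d r\le\|f_I\|_{L^m(0,s)}\|\nabla\varphi\|_{L^{m'}\RG}.
\]
Since $f$ has mean value zero, condition \eqref{hyp} holds with $g=2f_I$. This proves \eqref{pf}.

We have $f_I\le c\,f^{**}/\sqrt\ell$, the function $\ell$ is non-increasing, and $\ell(s)\le(1+\log\tau)\,\ell(s\tau)$ for $\tau\ge1$. Hence
\[
 \sqrt{\ell(s)}\,S_m(f_I)(s)\le c\int_1^\infty\sqrt{1+\log\tau}\,\biggl(\frac1{s\tau}\int_0^{s\tau}f^{**}(\varrho)^m\,\d\varrho\biggr)^{1/m}\frac{\d\tau}{\tau}.
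\]
For $q>m$, Minkowski's and Hardy's inequalities bound the $L^q(0,\infty)$ norm of the right-hand side by
\[
 c(p,q)\,\|f\|_{L^q\RG}\int_1^\infty\sqrt{1+\log\tau}\;\tau^{-1-1/q}\,\d\tau .
\]
Inequality \eqref{emb} follows.

As for optimality, we adapt the one-dimensional test functions of \cite{CMP}.
Assume that \eqref{emb} holds with a rearrangement-invariant space $Y\RG$ on the left-hand side.
Let $h\ge0$ be bounded and non-increasing on $(0,1)$, and set $r(x)=\gamma_1((|x_1|,\infty))$.
Let $u$ be a non-decreasing function of $x_1$ such that
\[
 |\nabla u(x)|^{p-1}=\frac1{I(r(x))}\int_0^{r(x)}h(\varrho)\sqrt{\ell(\varrho)}\,\d\varrho .
\]
Then $u$ is Lipschitz continuous, and an integration by parts shows that $-\lgn_pu=\sgn(x_1)\,h(r)\sqrt{\ell(r)}$.
Moreover, $|\nabla u|^{p-1}\ge c\,h(r)\ge c\,h(2r)$, and $2r$ is uniformly distributed in $(0,1)$ under $\gamma_n$.
Therefore $\|h\|_{Y(0,1)}\le c\,\|\sqrt\ell\,h\|_{L^q(0,1)}$, with $c$ independent of $h$.
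By monotone convergence, the same inequality holds for unbounded $h$. Thus $L^q(\log L)^{q/2}\RG$ is continuously embedded into $Y\RG$.
\end{proof}

\end{document}
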